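\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{\Large Sharpness of the Keldysh--Agmon condition for completeness
of root functions of elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a scalar elliptic differential operator of even order $m$ with
smooth coefficients in dimension $d$, and let its principal symbol take
values in the sector $|\arg\lambda|\le\theta<\pi$. By a theorem of Agmon,
which goes back to Keldysh, the root functions of $A$ are complete if
$\theta<\pi m/(2d)$. We prove that this angle cannot be increased. For
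every $d\ge2$ and $\theta>\pi/d$ we construct a second order Dirichlet
problem in a bounded smooth domain of $\R^d$ whose eigenvalues are positive
and simple, and whose eigenfunctions span a closed subspace of infinite
codimension. For $d\ge3$ the operator can be taken strongly elliptic. On
the torus we obtain examples of every even order $m<2d$. It follows that
$\sin(\pi/d)$ is the exact threshold for the relative bound of differential
perturbations which preserve completeness for self-adjoint second order
elliptic operators, and that an autonomous parabolic equation in a bounded
domain can have nonzero solutions decaying faster than every exponential.
\end{abstract}

\begin{center}
\S\,1. {\bf Introduction}
\end{center}

Much of the spectral theory of non-self-adjoint operators concerns sums
$A=T+B$, where $T$ is self-adjoint and $B$ is $p$-subordinate to $T$:
\begin{equation}\label{sub}
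\|Bu\|\le b\|Tu\|^p\|u\|^{1-p}+C\|u\|,\qquad u\in\mathcal D(T).
\end{equation}
One asks how much of the spectral expansion of $T$ survives. For $p<1$,
conditions giving an unconditional basis of invariant subspaces were found
by Markus and Matsaev \cite{Ma} and Shkalikov \cite{Sh}. Motovilov and
Shkalikov \cite{MSh} treated non-discrete spectra, and \cite{MiS} contains
recent results under local subordination. All these theorems restrict the
gaps or the density of the spectrum of $T$. Here we study the property
without which no expansion exists, whatever the grouping of terms or the
method of summation: completeness of the root vectors. For operators of
finite order it can be lost only at the endpoint $p=1$.

\begin{known}
Let $T$ be a positive self-adjoint operator with discrete spectrum whose
$k$th eigenvalue is at least $ck^{1/\rho}$, where $c>0$ and $\rho\ge1$.
Suppose that \eqref{sub} holds either with $p<1$, or with $p=1$ and
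$b<\sin\frac{\pi}{2\rho}$. Then the root vectors of $T+B$ are complete.
\end{known}

The case $p<1$ is contained in the theorem of Keldysh \cite{Ke}. For $p=1$
the resolvent is $O(|\lambda|^{-1})$ on each ray with
$|\arg\lambda|>\arcsin b$, and one applies the Phragm\'en--Lindel\"of
principle, see \cite[\S\,XI.9]{DS}.

For differential operators the same method gives a condition on the
principal symbol $a(x,\xi)$. We say that a scalar differential operator with
$C^\infty$ coefficients \emph{has angle} $\theta<\pi$ if
\[
a(x,\xi)\ne0,\qquad |\arg a(x,\xi)|\le\theta\qquad
\text{for all $x$ and all real }\xi\ne0 .
\]
Operators of angle $\theta<\pi/2$ are called strongly elliptic. The
following theorem is due to Agmon \cite{Ag}; for closed manifolds see
\cite{A1}.

\begin{known}
Let $A$ be an operator of even order $m$ and angle $\theta$ on a closed
$d$-dimensional manifold, or in a bounded smooth domain of $\R^d$ with the
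Dirichlet conditions. Then its spectrum is discrete. If
$\theta<\pi m/(2d)$, its root functions are complete in $L^2$.
\end{known}

Theorem B has been extended to conical singularities \cite{EKS,Kr} and to
Lipschitz domains \cite{A2}, with a restriction of the same kind on the
angle. For abstract operators such a restriction is necessary. Indeed,
fractional integration of order $1/\rho$ on an interval has singular
numbers of order $k^{-1/\rho}$, numerical range in the sector
$|\arg\lambda|\le\frac\pi{2\rho}$, and no eigenvalues.

Much less is known about differential operators. Seeley \cite{Se} gave an
elliptic operator with empty spectrum, but its symbol takes every argument.
Agranovich and Markus \cite{AM} gave further examples far from self-adjoint
ones, among them an operator with regular eigenvalue asymptotics and
incomplete root functions. In the other direction, Savchuk and Shkalikov
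\cite{SS} and Tumanov \cite{Tu} showed that the eigenfunctions of
$-d^2/dx^2+cx^\alpha$, $0<\alpha<2$, on the half-line stay complete beyond
the angle given by the abstract theory. As far as we know, it has remained
open whether the angle in Theorem~B is sharp, and even whether a strongly
elliptic Dirichlet problem in a bounded smooth domain can have incomplete
root functions. We answer both questions.

By a \emph{shell} we mean a bounded smooth domain in $\R^d$ whose closure
is diffeomorphic to $[0,1]\times\T^{d-1}$, where $\T=\R/2\pi\Z$. Examples
are an annulus in $\R^2$ and a tubular neighbourhood of an embedded torus
$\T^{d-1}\subset\R^d$. The main results are as follows.

\begin{theorem}
Let $d\ge2$, $\pi/d<\theta<\pi$, and let $\Omega\subset\R^d$ be a shell.
There is a second order operator $A$ of angle $\theta$, with coefficients
in $C^\infty(\overline\Omega)$ and domain $H^2(\Omega)\cap H^1_0(\Omega)$,
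such that
\begin{enumerate}
\item[(a)] the spectrum of $A$ consists of algebraically simple positive
eigenvalues $\mu_k\asymp k^{2/d}$;
\item[(b)] the closed span of the root functions of $A$ has infinite
codimension in $L^2(\Omega)$.
\end{enumerate}
Moreover, $A=A_0+B_1$, where $A_0$ has the same spectrum and a complete
system of eigenfunctions, and $B_1$ is a first order operator. With $A_0$
fixed, the coefficients of $B_1$ can be taken arbitrarily small in
$C^\infty$.
\end{theorem}

\begin{theorem}
{\rm(a)} Let $m\ge2$ be even and $\pi m/(2d)<\theta<\pi$. There is an
operator of order $m$ and angle $\theta$ on $\T^d$ whose root functions
span a closed subspace of infinite codimension.

{\rm(b)} Let $d\ge3$ and $b>\sin(\pi/d)$. There are second order
differential operators $T$ and $B$ on $\T^d$ with smooth coefficients such
that $T$ is elliptic, self-adjoint and positive, \eqref{sub} holds with
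$p=1$, and the root functions of $T+B$ span a closed subspace of infinite
codimension.
\end{theorem}

Thus the angle in Theorem B is exact whenever it imposes a restriction,
and the constant in Theorem A with $\rho=d/2$ is exact within the class of
differential operators. Theorem~1 also shows that beyond the critical angle
the principal symbol and the spectrum together do not determine
completeness.

\begin{corollary}
In every shell in $\R^d$, $d\ge3$, there is a strongly elliptic second
order operator $\mathcal A$ with smooth time-independent coefficients for
which the problem $\partial_tu+\mathcal Au=0$, $u|_{\partial\Omega}=0$, has
an infinite-dimensional space of solutions satisfying
$\|u(t)\|=O(e^{-Nt})$ as $t\to+\infty$ for every $N$.
\end{corollary}

We do not decide the boundary case $\theta=\pi m/(2d)$. The construction
uses the action of $\T^{d-1}$ on the shell, and it does not give an example
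in a ball.

Three familiar ideas enter the proof. A complex deformation of the variable
keeps the eigenvalues of an ordinary differential operator but can make its
resolvent very large, as for the operators studied by Davies \cite{Da}.
Perturbations with one-sided Fourier series do not move the spectrum, as in
the work of Gasymov \cite{Ga}. Lower bounds for holomorphic functions of a
random perturbation are used in the manner of Hager and Sj\"ostrand
\cite{HS}. What we add is a test for incompleteness (Proposition~1) and a
way to multiply the large resolvents of all Fourier modes in a
$(d-1)$-dimensional cube (Steps 3 and 5).

\begin{center}
\S\,2. {\bf Definitions and auxiliary propositions}
\end{center}

A \emph{root vector} of $A$ is a nonzero element of $\ker(A-\lambda)^j$ for
some $\lambda$ and $j$. A system is \emph{complete} if its linear span is
dense. We write $\log^+t=\max(0,\log t)$ and $\langle q\rangle=1+|q|$. The
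relation $X\asymp Y$ means that $cY\le X\le CY$ with positive constants.

The first proposition says that if the eigenvectors become large enough,
each in its own part of the space, then the coefficient functionals are
very small on their span.

\begin{proposition}
Let $A$ be a closed operator in a Hilbert space with
$\|(A+r)^{-1}\|\le K/r$ for all large $r>0$. Let $0<\mu_1<\mu_2<\dots$ be
isolated points of its spectrum, with eigenvectors $\psi_k$. Suppose that,
for some $\rho>0$ and all $r>0$, $k\ge1$,
\begin{equation}\label{count}
\#\{l:\mu_l\le r\}\le C_0r^\rho,\qquad
\sum_{l\ne k}\log^+\frac{\mu_k}{|\mu_l-\mu_k|}\le C_0\mu_k^\rho .
\end{equation}
Let $\Lambda\ge1$ and
\begin{equation}\label{tau}
\tau\ge C_0+C_0\Lambda^\rho\log\bigl(2\Lambda(1+2K)\bigr).
\end{equation}
Assume that for each large $k$ there is an orthogonal projection $E_k$ with
\begin{equation}\label{loc}
\|E_k\psi_k\|\ge e^{2\tau\mu_k^\rho},\qquad
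\|E_k\psi_l\|\le e^{\tau\mu_l^\rho/2}\quad\text{if }\mu_l>\Lambda\mu_k .
\end{equation}
Then there is a constant $C$ such that every finite sum
$g=\sum g_k\psi_k$ satisfies
\begin{equation}\label{coef}
|g_k|\le Ce^{-\tau\mu_k^\rho}\|g\|\qquad\text{for all }k .
\end{equation}
\end{proposition}

\noindent{\it Proof.} Choose $k_1$ so that \eqref{loc} holds for $k\ge k_1$
and $\sum_{l\ge k_1}e^{-\tau\mu_l^\rho/2}\le1/2$. Let the maximum
$X=\max_l|g_l|e^{\tau\mu_l^\rho}$ be attained at $l=k$. If $k<k_1$, then
$X\le C\|g\|$, because the Riesz projections of
$\mu_1,\dots,\mu_{k_1-1}$ are bounded.

Let $k\ge k_1$. Put $\nu=\mu_k$, $r=\Lambda\nu$ and
\[
f(\lambda)=\prod_{\mu_l\le r,\ l\ne k}\frac{\lambda-\mu_l}{\lambda+r}.
\]
The number $N$ of factors is at most $C_0\Lambda^\rho\nu^\rho$. If $k_1$
was taken large enough, then $\|f(A)\|\le(1+2K)^N$. Also $|f(\mu_l)|\le1$
for $\mu_l>r$, and by \eqref{count} and \eqref{tau}
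\[
|f(\nu)|\ge(2\Lambda)^{-N}e^{-C_0\nu^\rho}\ge(1+2K)^Ne^{-\tau\nu^\rho}.
\]
Apply $E_k$ to the identity
$g_kf(\nu)\psi_k=f(A)g-\sum_{\mu_l>r}g_lf(\mu_l)\psi_l$. This gives
\[
(1+2K)^NX\le(1+2K)^N\|g\|+X/2,
\]
and hence $X\le2\|g\|$. \hfill$\square$
\medskip

Next we need a version of the classical minimum modulus estimate.

\begin{proposition}
Let $f$ be holomorphic in the closed disc $|z|\le S$, where $S\ge4$.
Suppose that $f(0)\ne0$ and $|f(z)|\le S^N|f(0)|$ in this disc, with
$N\ge1$. Then for $t>0$ the inequality
\[
\log|f(z)|\ge\log|f(0)|-4Nt
\]
holds on the unit circle outside a set of measure at most $Ce^{-t}$, where
$C$ is an absolute constant. The same conclusion holds for every polynomial
of degree less than $N$ with $f(0)\ne0$.
\end{proposition}

\noindent{\it Proof.} We may assume $f(0)=1$. By Jensen's formula, $f$ has
at most $2N$ zeros $z_j$ in $|z|\le\sqrt S$. Put $P(z)=\prod(1-z/z_j)$.
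Since $|P|\ge1$ for $|z|=S$, the function $u=\log|f/P|$ is at most
$N\log S$ in the disc. It is harmonic for $|z|<\sqrt S$, and $u(0)=0$.
Harnack's inequality gives
\[
u\ge-\frac{2N\log S}{\sqrt S-1}\ge-4N\qquad\text{for }|z|=1 .
\]
The mean of $|1-z/z_j|^{-1/2}$ over the unit circle is bounded by an
absolute constant. By H\"older's inequality the same holds for
$|P|^{-1/(4N)}$, and therefore for $|f|^{-1/(4N)}$. Now apply Chebyshev's
inequality. A polynomial of degree less than $N$ satisfies the hypothesis
when $S$ is large. \hfill$\square$
\medskip

From now on $d\ge2$, $n=d-1$, $\rho=d/2$ and $I=[-\pi/2,\pi/2]$. For a
smooth positive function $w$ on $I$ and $\kappa\ge1$, let
$\lambda_1(\kappa)<\lambda_2(\kappa)<\dots$ be the eigenvalues of
\begin{equation}\label{SL}
-u''+\kappa u=\lambda wu,\qquad u(\pm\pi/2)=0 .
\end{equation}
For $\vartheta\in[0,1]^n$ and $\vartheta_0\in[n,n+1]$ put
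\[
\kappa_q=|q|^2+\vartheta\cdot q+\vartheta_0,\qquad q\in\Z^n .
\]
Then $1\le\kappa_q\asymp\langle q\rangle^2$, and $\kappa_q\ge q_n^2$ if
$q_n\ge0$.

\begin{proposition}
One can choose $\vartheta$ and $\vartheta_0$ so that the numbers
$\lambda_j(\kappa_q)$, $j\ge1$, $q\in\Z^n$, are pairwise distinct and have
the following properties. Arrange them as $\mu_1<\mu_2<\dots$, and let
$q(k)$ be the index $q$ belonging to $\mu_k$. Then $\mu_k^\rho\asymp k$,
$|q(k)|\le C\sqrt{\mu_k}$, the estimates \eqref{count} hold, and
\begin{equation}\label{sep}
|\mu_l-\mu_k|\ge c\mu_k^{-d-1}\qquad\text{if }q(l)\ne q(k).
\end{equation}
\end{proposition}

\noindent{\it Proof.} By the min-max principle,
$\lambda_j(\kappa)\asymp j^2+\kappa$. This gives the bounds on $\mu_k$, on
$q(k)$ and on the counting function. If $u$ is the $j$th eigenfunction,
then $\lambda_j'(\kappa)=\int u^2/\int wu^2\asymp1$.

Choose $(\vartheta,\vartheta_0)$ uniformly at random. For $q\ne q'$ the
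difference $\kappa_q-\kappa_{q'}$ depends only on $\vartheta$ and has
density at most $1$. Hence the pair $(\kappa_q,\kappa_{q'})$ has density at
most $1$. Since $\kappa_q$ ranges over an interval of length at most
$C\langle q\rangle$, the event
$|\lambda_j(\kappa_q)-\lambda_{j'}(\kappa_{q'})|\le\varepsilon$ has
probability at most $C\langle q\rangle\varepsilon$. For
$\varepsilon=c(j+j'+|q|+|q'|)^{-2d-2}$ with small $c$, these probabilities
sum to less than $1$. A choice avoiding all these events gives distinct
numbers and \eqref{sep}.

It remains to prove the second estimate in \eqref{count} for large
$\nu=\mu_k$. Take $\kappa=\kappa_{q(k)}$, and let $u_\lambda$ solve the
equation in \eqref{SL} with $u_\lambda(-\pi/2)=0$, $u_\lambda'(-\pi/2)=1$.
For $|\lambda-\nu|\le1$, Gronwall's inequality bounds $u_\lambda$ and
$\partial_\lambda u_\lambda$ by $e^{C\sqrt\nu}$. If such a $\lambda\ne\nu$
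is an eigenvalue, then by orthogonality
\[
c\nu^{-3/2}\le\int wu_\nu^2=\int wu_\nu(u_\nu-u_\lambda)
\le e^{C\sqrt\nu}|\lambda-\nu| .
\]
So the $O(\sqrt\nu)$ nonzero terms with $q(l)=q(k)$ contribute
$O(\nu)=O(\nu^\rho)$.

Finally, for $1\le t\le\nu$ at most $C\nu^{n/2}\sqrt t$ of the $\mu_l$
satisfy $|\mu_l-\nu|\le t$. Indeed, each of $j,q_1,\dots,q_{n-1}$ takes
$O(\sqrt\nu)$ values, and then $q_n^2+\vartheta_nq_n$ is confined to an
interval of length $Ct$. By \eqref{sep}, the remaining terms therefore
contribute at most
\[
C\nu^{n/2}\log\nu+C\nu^{n/2}\int_1^\nu t^{-1/2}\,dt\le C\nu^\rho .
\]
This proves the proposition. \hfill$\square$

\begin{center}
\S\,3. {\bf Proof of the main theorems}
\end{center}

Steps 1--7 prove Theorem 1, and Step 8 deduces Theorem 2 and Corollary~1.
A diffeomorphism preserves the set of values of the principal symbol and
induces an isomorphism of the $L^2$ and Sobolev spaces. We may therefore
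work in
\[
H=L^2(I\times\T^n)=\bigoplus_{q\in\Z^n}H_q,\qquad
H_q=\{u(x)e^{iq\cdot y}:u\in L^2(I)\},
\]
with normalized measure on $\T^n$. We call $q$ the \emph{mode}, and we put
$\mathcal D=H^2\cap H^1_0$ and $D_j=-i\partial/\partial y_j$.
\medskip

{\it Step 1.} We define $A_0$. Fix $\alpha\in(d-1,d)$ and
$\eta\in(0,1/4)$ with
\begin{equation}\label{angle}
\pi/\alpha+2\eta<\theta,
\end{equation}
and put $\sigma=d-\alpha\in(0,1)$. The hypothesis $\theta>\pi/d$ is used
only to make this choice. In the strip $|\im z|<\eta$ the function
\[
\cosh2\eta-\cos2z=2\sin(z-i\eta)\sin(z+i\eta)
\]
has positive real part. Hence
\[
w(z)=(\cosh2\eta-\cos2z)^{-2/\alpha}
\]
is holomorphic and even there, and $|\arg w|<\pi/\alpha$. It is positive on
$I$, where its maximum is $w(0)$. The function $w(it)$ is positive and
increasing for $0\le t<\eta$. Apply Proposition 3 to this $w$.

For $0<t\le\eta$ consider the curve
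\[
\gamma_t(x)=x+i(\eta-t)\cos x,\qquad x\in I .
\]
It joins the ends of $I$, and $\gamma_\eta$ is $I$ itself. We have
$\re\gamma_t'=1$, $\re(1/\gamma_t')\ge1/2$, $|\gamma_t'|\le2$,
$|\arg\gamma_t'|\le\eta$, and
\begin{equation}\label{w}
|w(\gamma_t(x))|\asymp(|x|+t)^{-2/\alpha}.
\end{equation}

Let $M$ be a large number, to be fixed in Step 7. Put
$\delta=M^{-\alpha}<\eta/2$ and $\gamma=\gamma_\delta$. When $w$ appears as
a coefficient of an operator it means $w(\gamma(x))$, so that
$c\le|w|\le CM^2$. With $\partial_z=\gamma'(x)^{-1}\partial_x$, define
\[
A_0=w^{-1}\bigl(-\partial_z^2-\Delta_y+\vartheta\cdot D+\vartheta_0\bigr)
\qquad\text{on }\mathcal D .
\]
The principal symbol is $w^{-1}(\gamma'^{-2}\xi_x^2+|\xi_y|^2)$. By
\eqref{angle}, $A_0$ has angle $\theta$.

\emph{From now on the constants $c,C$, with or without numerical
subscripts or stars, and those in $O(\cdot)$, do not depend on $M$.}
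Constants $C_M$, the meaning of ``large $k$'', and the symbol $o(\cdot)$ as
$k\to\infty$ may depend on $M$.

Let $\kappa=\kappa_q$. Let $u_\pm$ be nonzero solutions of
$u''=(\kappa-\lambda w)u$, holomorphic in the strip, with
$u_\pm(\pm\pi/2)=0$. Their Wronskian $W=u_-'u_+-u_-u_+'$ vanishes exactly
when $\lambda$ is an eigenvalue of \eqref{SL}. For other $\lambda$ put
\[
G_q^t(x,x')=\frac{u_-(\gamma_t(x))\,u_+(\gamma_t(x'))}{W}\quad(x\le x'),
\qquad G_q^t(x',x)=G_q^t(x,x'),
\]
and $G_q=G_q^\delta$. The inverse of $-\partial_z^2+\kappa_q-\lambda w$
with Dirichlet conditions is
\[
(R_q(\lambda)f)(x)=\int_IG_q(x,x')f(x')\gamma'(x')\,dx' .
\]

Suppose that $|\lambda w|\le\kappa/4$ on $\gamma_t$. The function
$v=G_q^t(\cdot,x')$ solves
$-(v'/\gamma_t')'+\gamma_t'(\kappa-\lambda w)v=\delta_{x'}$, where
$\delta_{x'}$ is the unit mass at $x'$. Multiplying by $\bar v$ and taking
real parts gives
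\[
\sqrt\kappa\,\|v\|_\infty^2\le\tfrac12\|v'\|^2+\tfrac\kappa2\|v\|^2
\le\|v\|_\infty .
\]
The same computation applies to a right-hand side in $L^2$. By \eqref{w}
there is thus a constant $C_*$ such that
\begin{align}
|G_q^t|&\le1&&\text{if }\kappa_q\ge C_*|\lambda|t^{-2/\alpha},\label{co1}\\
\|R_q(\lambda)\|&\le4/\kappa_q&&\text{if }\kappa_q\ge C_*M^2|\lambda|.
\label{co2}
\end{align}

For $\lambda\notin\{\mu_k\}$, \eqref{co2} shows that
$R(\lambda)=\bigoplus R_q(\lambda)$ maps $H$ boundedly onto $\mathcal D$,
and $(A_0-\lambda)^{-1}=R(\lambda)w$. With the normalization
$u_\pm'(\pm\pi/2)=1$, the function $W$ is the characteristic function of
the self-adjoint problem \eqref{SL}, so its zeros are simple. The resolvent
therefore has a simple pole with a residue of rank one at each $\mu_k$.
Thus the spectrum of $A_0$ consists of the algebraically simple eigenvalues
$\mu_k$ and does not depend on $M$. We write the eigenfunctions as
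\[
\Phi_k=\phi_k(x)e^{iq(k)\cdot y},\qquad|\phi_k(0)|^2+|\phi_k'(0)|^2=1 .
\]
By Gronwall's inequality, $\|\Phi_k\|\le e^{CM\sqrt{\mu_k}}$. The $\Phi_k$
are complete, by Theorem~B with $d=1$ applied in each $H_q$.

The plan is as follows. At $\lambda=\mu_k$ there are about
$(M\sqrt{\mu_k})^{d-1}$ modes for which $G_q(0,0)$ exceeds
$\exp(c\delta M\sqrt{\mu_k})$. We construct a perturbation that keeps the
spectrum and leads $\Phi_k$ through all these modes in succession. The
factors multiply to $\exp(cM^\sigma\mu_k^\rho)$. Since $\sigma>0$, this is
enough for Proposition~1 when $M$ is large.
\medskip

{\it Step 2.} We estimate $R_q$ from above. Let $\lambda=\nu=\mu_k$ with
$k$ large, let $q\ne q(k)$, and let $\kappa=\kappa_q\le C_*M^2\nu$. We
claim that
\begin{equation}\label{up}
\|R_q(\nu)\|\le\nu^C\exp\bigl(C\nu^{\alpha/2}\langle q\rangle^{1-\alpha}\bigr).
\end{equation}

Put $t_0=\min\{\eta,(C_*\nu/\kappa)^{\alpha/2}\}$, so that $t_0\ge\delta$.
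If $t_0<\eta$, then $|G_q^{t_0}|\le1$ by \eqref{co1}. If $t_0=\eta$, expand
the kernel in the eigenfunctions of \eqref{SL}. The Cauchy--Schwarz
inequality, \eqref{co1} at $\lambda=0$, and \eqref{sep} give
\[
|G_q^\eta|\le\sup_j\frac{\lambda_j(\kappa)}{|\lambda_j(\kappa)-\nu|}
\le C\nu^{d+2}.
\]

We may assume $M^2\le\nu$, so $|\kappa-\nu w|\le C\nu^2$ on $\gamma_{t_0}$.
On an arc of this curve lying over an interval of length $\nu^{-3}$, the
quantity $|u|+|u'|$ for a solution $u$ varies by a bounded factor, and it is
at most $C\nu^3$ times the maximum of $|u|$ on the arc. Given $x\le x'$,
choose two such intervals within distance $2\nu^{-3}$ of $x$ and $x'$
respectively, the first to the left of the second. The bound on
$G_q^{t_0}$ then yields
\begin{equation}\label{data}
(|u_-|+|u_-'|)(\gamma_{t_0}(x))\cdot(|u_+|+|u_+'|)(\gamma_{t_0}(x'))
\le\nu^C|W| .
\end{equation}

Now fix $x$ and follow the segment $t\mapsto\gamma_t(x)$ from $t=t_0$ to
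$t=\delta$. On it $|\kappa-\nu w|\le\beta(t)^2$, where
$\beta(t)=C\sqrt\nu\,t^{-1/\alpha}$ and $1\le\beta\le C\nu$. The function
$Y=\beta|u|+|u'|$ satisfies $|dY/dt|\le(\beta+1/t)Y$ almost everywhere.
Since $\alpha>1$, it grows at most by the factor
\[
\delta^{-1}\exp\bigl(C\sqrt\nu\,t_0^{1-1/\alpha}\bigr)
\le\delta^{-1}\exp\bigl(C\nu^{\alpha/2}\kappa^{(1-\alpha)/2}\bigr).
\]
Apply this to both factors in \eqref{data}. The resulting bound on $G_q$
proves \eqref{up}.
\medskip

{\it Step 3.} We estimate $G_q$ from below near the origin. Let
$\lambda=\nu>0$ and $\kappa=\kappa_q\ge2w(0)\nu$. We show that
$G_q(0,0)>0$ and
\begin{equation}\label{flat}
G_q(x,x')=G_q(0,0)\bigl(1+O(M\sqrt\kappa\,\varepsilon)\bigr)
\quad\text{for }|x|,|x'|\le\varepsilon\le\frac1{M\sqrt\kappa}.
\end{equation}
We also show that, for a suitable $c_*>0$ and large $\nu$,
\begin{equation}\label{low}
G_q(0,0)\ge e^{\delta\sqrt\kappa/2}\qquad
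\text{if, in addition, }\kappa\le c_*M^2\nu .
\end{equation}

On $I$ we have $\kappa/2\le\kappa-\nu w\le\kappa$. We can therefore
normalize $u_+(0)=1$, and Sturm comparison gives
$\ell:=-u_+'(0)\asymp\sqrt\kappa$. Take $u_-(z)=u_+(-z)$, so that
$W=2\ell$. For $0\le t\le\eta-\delta$ put $v(t)=u_+(it)$. Since $u_+$ is
real on $I$, we have $u_-(it)=\overline{v(t)}$, and
\[
G_q(0,0)=\frac{|v(\eta-\delta)|^2}{2\ell}.
\]

The function $v$ solves $v''=Uv$ with $v(0)=1$, $v'(0)=-i\ell$, where
$U(t)=\nu w(it)-\kappa$ is real and increasing. Hence
$\im(\bar vv')=-\ell$, and $|v'|^2-U|v|^2$ is non-increasing. Thus
\begin{equation}\label{energy}
\ell\le|v|\,|v'|,\qquad|v'|^2\le C\kappa+U|v|^2 .
\end{equation}
As $U\le CM^2\kappa$, these inequalities give $|v|\ge c/M$ and then
$|v'/v|\le CM\sqrt\kappa$. So $G_q(0,0)>0$, and
$|u_\pm'/u_\pm|\le CM\sqrt\kappa$ at the point $\gamma(0)$. Since
$|\kappa-\nu w|\le CM^2\kappa$ on $\gamma$, integration of the equation
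from this point gives \eqref{flat}.

By \eqref{w} we can choose $c_*$ so that $w(it)\ge2c_*M^2$ on
$[\eta-2\delta,\eta-\delta]$. If $\kappa\le c_*M^2\nu$, then $U\ge\kappa$
on this interval. Since $U(0)<0$, the function $U$ has a zero
$t_1<\eta-2\delta$. Put $r=|v|$. By \eqref{energy}, $|v'|\le C\sqrt\kappa$
on $[0,t_1]$, so $r(t_1)\le C\sqrt\kappa$. Moreover,
\[
r''=Ur+\ell^2r^{-3}\ge Ur,
\]
so $r$ is convex to the right of $t_1$. Let $t_2=\eta-3\delta/2$. If
$r'(t_2)\le0$, then
\[
r(t_1)\ge r(\eta-2\delta)\ge r(t_2)\cosh(\delta\sqrt\kappa/2)
\ge cM^{-1}\cosh(\delta\sqrt\kappa/2),
\]
which is impossible for large $\nu$. Hence $r'(t_2)>0$, and
$r(\eta-\delta)\ge cM^{-1}\cosh(\delta\sqrt\kappa/2)$. Thus
$G_q(0,0)\ge cM^{-2}\kappa^{-1/2}e^{\delta\sqrt\kappa}$, and \eqref{low}
follows.
\medskip

{\it Step 4.} We describe a class of perturbations that keep the spectrum.
Call $s\in\Z^n\setminus\{0\}$ \emph{positive}, and write $s\succ0$, if its
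last nonzero coordinate is positive. Sums of positive vectors are positive.
Consider the operators
\[
V=\sum_{s\succ0}e^{is\cdot y}\bigl(f_s(x)+g_s(x)D_n\bigr),\qquad
\|V\|_*:=\sum_s\bigl(\|f_s\|_\infty+\|g_s\|_\infty\bigr)<1,
\]
and put $A_V=A_0-w^{-1}V$ on $\mathcal D$. The term with index $s$, which
we call the \emph{step} $s$, maps $H_q$ to $H_{q+s}$ with norm at most
$\langle q\rangle(\|f_s\|_\infty+\|g_s\|_\infty)$.

Let $\lambda\notin\{\mu_k\}$ and
$b_q(\lambda)=\max\{1,\langle q\rangle\|R_q(\lambda)\|\}$. By \eqref{co2},
$b_q=1$ for all but finitely many $q$. Expand $(VR(\lambda))^N$ as a sum
over sequences of $N$ steps. Each term maps different modes to different
modes, and a path of positive steps visits no mode twice. Therefore
\begin{equation}\label{path}
\|(VR(\lambda))^N\|\le\|V\|_*^N\prod_qb_q(\lambda).
\end{equation}
So $(A_V-\lambda)^{-1}=R(\lambda)(1-VR(\lambda))^{-1}w$ exists and is
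compact. The same holds for $A_{tV}$, $0\le t\le1$. The Riesz projections
depend continuously on $t$, so their ranks are constant. Thus the spectrum
of $A_V$ consists of the algebraically simple eigenvalues $\mu_k$.

The eigenfunctions are
\begin{equation}\label{psi}
\psi_k(V)=\sum_{N\ge0}(R(\mu_k)V)^N\Phi_k .
\end{equation}
Here $R(\mu_k)$ acts only on modes $q$ with $q-q(k)\succ0$, where it is
defined. Estimate \eqref{path} holds on the sum of these modes. The series
therefore converges in $\mathcal D$, depends holomorphically on $V$, and
satisfies $A_V\psi_k=\mu_k\psi_k$. Its component in $H_{q(k)}$ is
$\Phi_k\ne0$.

Let $P_h$ be the orthogonal projection onto the sum of the $H_q$ with
$q_n\le h$. The coordinate $q_n$ does not decrease along a path. Hence, for
$\|V\|_*\le1/2$,
\[
\|P_h\psi_k(V)\|\le2\langle q(k)\rangle\|\Phi_k\|
\prod_{q\ne q(k),\ q_n(k)\le q_n\le h}b_q(\mu_k).
\]
For large $k$ the factors with $\kappa_q\ge C_*M^2\mu_k$ equal $1$. There
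are $O(M^n\mu_k^{n/2})$ other factors, and we estimate them by \eqref{up}.
The powers of $\mu_k$ contribute $\exp(o(\mu_k^\rho))$ in total. Since
$n-1<\alpha-1<n$,
\[
\sum_{q\in\Z^n,\ |q_n|\le h'}\langle q\rangle^{1-\alpha}
\le C\sum_{|j|\le h'}\langle j\rangle^{n-\alpha}\le C(h')^\sigma
\qquad(h'\ge1).
\]
Take $h'=h+C\sqrt{\mu_k}$ and recall that $\alpha+\sigma=2\rho$. We obtain
\begin{equation}\label{upper}
\log\|P_h\psi_k(V)\|\le C_1\bigl(h^\sigma\mu_k^{\alpha/2}+\mu_k^\rho\bigr)
\end{equation}
for large $k$, uniformly in $h\ge0$ and $\|V\|_*\le1/2$.
\medskip

{\it Step 5.} We construct a perturbation that makes one eigenfunction
large. Let $k$ be large, and put
\[
\nu=\mu_k,\qquad L=L_k=\lceil c_1M\sqrt\nu\,\rceil,\qquad
\mathcal B=\{2L,\dots,3L-1\}^n .
\]
The constant $c_1$ is so small that $\kappa_q\le c_*M^2\nu$ for
$q\in\mathcal B$. We take $M$ so large that $|q(k)|\le L$ and
$4L^2\ge2w(0)\nu$. Then \eqref{flat} applies to all modes with $q_n\ge2L$,
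and \eqref{low} gives
\begin{equation}\label{cube}
G_q(0,0)\ge e^{\delta L},\qquad q\in\mathcal B .
\end{equation}

Let $q^-=(2L,\dots,2L)$ and $q^+=(3L-1,\dots,3L-1)$. With $e_j$ the
standard basis of $\Z^n$, introduce the positive vectors
\[
s^0=q^--q(k),\qquad s^j=e_j-(L-1)(e_1+\dots+e_{j-1}),\quad1\le j\le n .
\]
All coordinates of $s^0$ lie in $[L,3L]$. Define the \emph{height} of $q$
as $\chi_k(q)=\sum_jq_jL^{j-1}$. Then $\chi_k(s^j)=1$ for $1\le j\le n$.
Adding $1$ to a number written in base $L$ changes its vector of digits by
one of these $s^j$. So there is a path with steps $s^1,\dots,s^n$ that goes
from $q^-$ to $q^+$ through all points of $\mathcal B$.

Fix an even function $\zeta\ge0$ in $C_0^\infty(-1,1)$ with integral $1$.
Put $\varepsilon=L^{-2n-3}$ and
$\zeta_k(x)=\varepsilon^{-1}\zeta(x/\varepsilon)$, and define
\begin{gather*}
V_k=\zeta_k(x)\Bigl(\overline{\phi_k(x)}\,e^{is^0\cdot y}
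+\sum_{j=1}^ne^{is^j\cdot y}\bigl(D_n-q_n(k)\bigr)\Bigr),\\
F_k(V)=\bigl(\psi_k(V),\ \zeta_ke^{iq^+\cdot y}\bigr)_H .
\end{gather*}
For $|x|\le\varepsilon$ the equation for $\phi_k$ gives
$\phi_k(x)=\phi_k(0)+x\phi_k'(0)+O(L^2x^2)$. By the normalization of
$\phi_k$,
\[
\int\zeta_k|\phi_k|^2\,dx\ge c\varepsilon^2 .
\]
Differentiating the equation shows that each derivative of $\phi_k$ on this
interval grows at most like a power of $k$. The same is then true of
$\|V_k\|_*$ and of each $C^r$ norm of the coefficients of $V_k$.

We compute $F_k(tV_k)$ from \eqref{psi}. The steps $s^1,\dots,s^n$
annihilate $\Phi_k$, so a contributing path begins with $s^0$. It cannot
use $s^0$ again, since this would give $q_n\ge3L>q^+_n$. Comparing heights,
we see that it has exactly $N=L^n$ steps. Let
$q^{(1)}=q^-,\dots,q^{(N)}=q^+$ be its modes. Its contribution is
\[
t^N\prod_{j=1}^{N-1}\bigl(q_n^{(j)}-q_n(k)\bigr)
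\int|\phi_k(x_0)|^2\prod_{j=1}^NG_{q^{(j)}}(x_j,x_{j-1})\gamma'(x_{j-1})
\prod_{j=0}^N\zeta_k(x_j)\,dx_j .
\]
All these modes satisfy $q_n\ge2L$ and $|q|\le CL^{n+1}$. The factors
$q_n^{(j)}-q_n(k)$ are therefore at least $1$. By \eqref{flat}, on the
support of the integrand,
\[
\prod_{j=1}^NG_{q^{(j)}}(x_j,x_{j-1})\gamma'(x_{j-1})
=\bigl(1+O(NML^{n+1}\varepsilon)\bigr)\prod_{j=1}^NG_{q^{(j)}}(0,0),
\]
and $NML^{n+1}\varepsilon=ML^{-2}\to0$. Thus, after division by $t^N$,
every contribution has positive real part. We keep only the path through
all of $\mathcal B$ and use \eqref{cube}. For large $k$ and
$\|tV_k\|_*<1$ this gives
\begin{equation}\label{one}
|F_k(tV_k)|\ge c\,\varepsilon^2\,|t|^{L^n}e^{\delta L^d}.
\end{equation}

{\it Step 6.} We find one perturbation that works for all large $k$. Let
$\omega_k$ be independent random variables, uniformly distributed on the
unit circle. Put $r_k=\exp(-\mu_k^{1/4})$ and
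\[
V=\sum_{k\ge k_0}r_k\omega_kV_k .
\]
Since $\mu_k\asymp k^{1/\rho}$, the coefficients of this series converge in
$C^\infty$, uniformly in the phases, and the sum tends to zero as
$k_0\to\infty$. Take $k_0$ so large that Step 5 applies for $k\ge k_0$ and
\begin{equation}\label{small}
\sum_{k\ge k_0}r_k^{1/2}\|V_k\|_*\le1/4 .
\end{equation}
We claim that almost surely
\begin{equation}\label{all}
\log|F_k(V)|\ge\delta L_k^d-o(\mu_k^\rho).
\end{equation}

Fix a large $k$. Write $V=V^-+V^0+V^+$, where the three parts consist of
the terms with index less than, equal to, and greater than $k$. Since
$L_k^n\mu_k^{1/4}=o(\mu_k^\rho)$, \eqref{one} gives \eqref{all} with $V^0$
in place of $V$. We restore $V^-$ and $V^+$ in turn.

For $l\le k$ we have $L_l\le L_k$, so every step occurring in $V_l$
increases the height $\chi_k$ by at least $1$. Also
$\chi_k(q^+-q(k))\le CL_k^n$. Therefore
\[
f(z)=F_k(zV^-+V^0)
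\]
is a polynomial of degree less than $N_1=CL_k^n$, and $f(0)\ne0$.
Multiplying all $\omega_l$, $l<k$, by a common number of modulus one does
not change the joint distribution of the phases. Averaging over this number
and applying Proposition~2 with $t=2\log k$, we find that
\begin{equation}\label{first}
\log|F_k(V^-+V^0)|\ge\log|F_k(V^0)|-8N_1\log k
\end{equation}
outside an event of probability $O(k^{-2})$.

Next consider
\[
g(z)=F_k(V^-+V^0+zV^+),\qquad|z|\le S:=r_k^{-1/2}.
\]
By \eqref{small}, the argument of $F_k$ has $\|\cdot\|_*\le1/2$ in this
disc. So $g$ is holomorphic there, and $|g|\le\exp(C_M\mu_k^\rho)$ by
\eqref{upper} with $h=3L_k$. The event \eqref{first} does not involve
$V^+$, and on it $|g(0)|\ge1$ for large $k$. On this event Proposition~2
applies with $N_2=2C_M\mu_k^{\rho-1/4}$. Rotating the phases $\omega_l$,
$l>k$, in the same way, we obtain
\[
\log|F_k(V)|\ge\log|F_k(V^-+V^0)|-8N_2\log k
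\]
outside a further event of probability $O(k^{-2})$. Since
$(N_1+N_2)\log k=o(\mu_k^\rho)$, the Borel--Cantelli lemma proves
\eqref{all}.

Fix phases for which \eqref{all} holds, and put $A=A_V$ and
$\psi_k=\psi_k(V)$. We have $\delta L_k^d\ge c_1^dM^\sigma\mu_k^\rho$, and
$\|\zeta_k\|$ grows like a power of $k$. Hence, for large $k$,
\begin{equation}\label{lower}
\|P_{3L_k}\psi_k\|\ge e^{2\tau\mu_k^\rho},\qquad
\tau:=\tfrac13c_1^dM^\sigma .
\end{equation}

{\it Step 7.} We check the remaining hypotheses of Proposition 1 and fix
$M$. Let $r>0$ and $(A+r)u=f$, and put $\varphi=\frac12\arg w$. Multiply
the equation by $w\gamma'e^{-i\varphi}\bar u$ and integrate by parts. The
coefficients of $|\partial_xu|^2$, $|\nabla_yu|^2$ and $r|u|^2$ are
\[
e^{-i\varphi}/\gamma',\qquad e^{-i\varphi}\gamma',\qquad
|w|e^{i\varphi}\gamma' .
\]
By \eqref{angle} their arguments are less than $\theta/2<\pi/2$ in absolute
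value, so their real parts are at least $c$. The other terms on the left
are bounded by $C_M\|u\|_{H^1}\|u\|$ and are absorbed for large $r$. The
right side is at most $CM^2\|f\|\,\|u\|$. Thus $\|(A+r)^{-1}\|\le K/r$ for
large $r$, with $K=CM^2$.

Take $E_k=P_{3L_k}$. The first inequality in \eqref{loc} is \eqref{lower}.
If $k$ is large and $\mu_l>\Lambda\mu_k$, then
$3L_k\le4c_1M\Lambda^{-1/2}\sqrt{\mu_l}$, and \eqref{upper} gives
\[
\log\|E_k\psi_l\|\le
\bigl(C_1(4c_1)^\sigma\Lambda^{-\sigma/2}M^\sigma+C_1\bigr)\mu_l^\rho .
\]
Choose $\Lambda\ge1$, independent of $M$, so that the first term in the
parentheses is at most $\tau/4$. Then fix $M$ so large that $C_1\le\tau/4$
and \eqref{tau} holds. This is possible because $\tau$ is a positive
multiple of $M^\sigma$, while the right side of \eqref{tau} is $O(\log M)$.
This choice of $M$ does not depend on $k_0$ or on the phases.
Proposition~1 now gives \eqref{coef}.

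Let $\mathcal E$ be the closed span of the $\psi_k$. By Step 4 it contains
all root functions of $A$. By \eqref{coef}, the functional $g\mapsto g_k$
extends to $\mathcal E$ with norm at most a constant times
$e^{-\tau\mu_k^\rho}$. By \eqref{upper},
$\|P_0\psi_k\|\le e^{\tau\mu_k^\rho/4}$ for large $k$. Consequently the
series of rank one operators
\[
P_0g=\sum_kg_kP_0\psi_k,\qquad g\in\mathcal E,
\]
converges in operator norm, and the restriction of $P_0$ to $\mathcal E$ is
compact. So $\mathcal E\cap P_0H$ is finite-dimensional. Since $P_0H$ is
infinite-dimensional, $\mathcal E$ has infinite codimension. Theorem~1 is
proved, with $B_1=-w^{-1}V$.
\medskip

{\it Step 8.} We deduce the other statements. The formula for $\gamma$
makes sense for all real $x$, and $\gamma(\pi-x)=\pi-\gamma(x)$. The
functions $\gamma'$ and $w\circ\gamma$ are $2\pi$-periodic and invariant
under the reflection $x\mapsto\pi-x$. The coefficients of $V$ vanish near
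the ends of $I$, and we extend them by this reflection. We obtain an
operator $\widetilde A$ of angle $\theta$ on $\T^d$ that commutes with the
reflection. Its part in the space of odd functions is unitarily equivalent
to $A$. The odd part of each root function of $\widetilde A$ therefore
corresponds to an element of $\mathcal E$. This proves Theorem~2(a) for
$m=2$.

For $m=2j$, construct $\widetilde A$ with angle $\theta/j>\pi/d$. Then
$\widetilde A^j$ has order $m$ and angle $\theta$. Its root subspaces are
finite-dimensional and invariant under $\widetilde A$, so they are spanned
by root functions of $\widetilde A$. This proves Theorem~2(a).

For Theorem 2(b), choose $\theta\in(\pi/d,\pi/2)$ with $\sin\theta<b$, and
put
\[
T=1-\frac1{\cos\theta}\operatorname{div}\bigl(|w|^{-1}\nabla\bigr),
\qquad B=\widetilde A-T .
\]
The ratio of the principal symbols of $\widetilde A$ and $T$ differs from
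$e^{-i\arg w}\cos\theta$ by at most $|\gamma'^{-2}-1|\le3\eta$. Since
$|\arg w|\le\theta$, we have $|e^{-i\arg w}\cos\theta-1|\le\sin\theta$. In
Step 1 we may require $\sin\theta+3\eta<b$. Then the fourth order operator
$b^2T^2-B^*B$ has a positive principal symbol. G\aa rding's inequality
gives $\|Bu\|^2\le b^2\|Tu\|^2+\mathrm{const}\,\|u\|^2$, which implies
\eqref{sub} with $p=1$.

Finally, take the operator $A$ of Theorem 1 with $\theta<\pi/2$, and put
$\mathcal A=A^*$. This is again a strongly elliptic Dirichlet operator with
smooth coefficients, and $-\mathcal A$ generates an analytic semigroup.
Every $f\perp\mathcal E$ is annihilated by all Riesz projections of
$\mathcal A$. So, for every $N$, it lies in an invariant subspace on which
the spectrum of $\mathcal A$ is contained in $[N+1,\infty)$. For an
analytic semigroup the growth bound equals the spectral bound, and hence
$\|e^{-t\mathcal A}f\|=O(e^{-Nt})$. This proves Corollary~1.
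\hfill$\square$

\begin{thebibliography}{99}\small

\bibitem{Ag} S. Agmon, On the eigenfunctions and on the eigenvalues of
general elliptic boundary value problems, {\it Comm. Pure Appl. Math.}
{\bf 15} (1962), 119--147.

\bibitem{A1} M.\,S. Agranovich, Elliptic operators on closed manifolds, in:
{\it Encyclopaedia Math. Sci.} {\bf 63}, Springer, 1994.

\bibitem{A2} M.\,S. Agranovich, Spectral problems in Lipschitz domains in
Sobolev-type Banach spaces, {\it Mem. Differ. Equ. Math. Phys.} {\bf 65}
(2015), 11--21.

\bibitem{AM} M.\,S. Agranovich, A.\,S. Markus, On spectral properties of
elliptic pseudo-differential operators far from self-adjoint ones,
{\it Z. Anal. Anwend.} {\bf 8} (1989), 237--260.

\bibitem{Da} E.\,B. Davies, Semi-classical states for non-self-adjoint
Schr\"odinger operators, {\it Comm. Math. Phys.} {\bf 200} (1999), 35--41.

\bibitem{DS} N. Dunford, J.\,T. Schwartz, {\it Linear Operators, Part II},
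Interscience, 1963.

\bibitem{EKS} Yu.\,V. Egorov, V.\,A. Kondratiev, B.-W. Schulze, On
completeness of root functions of elliptic boundary problems in a domain
with conical points on the boundary, {\it C. R. Acad. Sci. Paris, Ser. I}
{\bf 334} (2002), 649--654.

\bibitem{Ga} M.\,G. Gasymov, Spectral analysis of a class of second-order
non-self-adjoint differential operators, {\it Funct. Anal. Appl.} {\bf 14}
(1980), 11--15.

\bibitem{HS} M. Hager, J. Sj\"ostrand, Eigenvalue asymptotics for randomly
perturbed non-selfadjoint operators, {\it Math. Ann.} {\bf 342} (2008),
177--243.

\bibitem{Ke} M.\,V. Keldysh, On the completeness of the eigenfunctions of
some classes of non-selfadjoint linear operators, {\it Russian Math.
Surveys} {\bf 26}:4 (1971), 15--44.

\bibitem{Kr} T. Krainer, On the completeness of generalized eigenfunctions
of elliptic cone operators, arXiv:1004.0391.

\bibitem{Ma} A.\,S. Markus, {\it Introduction to the Spectral Theory of
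Polynomial Operator Pencils}, Amer. Math. Soc., 1988.

\bibitem{MiS} B. Mityagin, P. Siegl, Riesz property in the case of multiple
eigenvalues, arXiv:2605.04659.

\bibitem{MSh} A.\,K. Motovilov, A.\,A. Shkalikov, Preserving of the
unconditional basis property under non-self-adjoint perturbations of
self-adjoint operators, arXiv:1801.09789.

\bibitem{SS} A.\,M. Savchuk, A.\,A. Shkalikov, Spectral properties of the
complex Airy operator on the half-line, {\it Funct. Anal. Appl.} {\bf 51}
(2017), 66--79.

\bibitem{Se} R. Seeley, A simple example of spectral pathology for
differential operators, {\it Comm. Partial Differential Equations} {\bf 11}
(1986), 595--598.

\bibitem{Sh} A.\,A. Shkalikov, Perturbations of self-adjoint and normal
operators with discrete spectrum, {\it Russian Math. Surveys} {\bf 71}
(2016), 907--964.

\bibitem{Tu} S. Tumanov, Completeness theorem for the system of
eigenfunctions of the complex Schr\"odinger operator
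$\mathcal L_{c,\alpha}=-d^2/dx^2+cx^\alpha$, arXiv:2101.01680.

\end{thebibliography}

\end{document}
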